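\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\spa}{\operatorname{span}}
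\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title[Weakly mixing non-homogeneous measures]{On Weakly Mixing Non-Homogeneous Measures for Higher Rank Diagonal Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split simple real Lie group of type $G_2$, $E_7$, $E_8$, $B_{2n+1}$ or $D_{2n}$, of rank at least two, and let $T$ be a maximal split torus.
For $\Gamma=G(\ZZ)$, and also for a family of uniform lattices, we construct singular, fully supported $T$-invariant probability measures on $G/\Gamma$ for which every nontrivial element of $T$ is weakly mixing.
These measures have no rank one factor, algebraic or measurable. This disproves the conjecture, going back to Katok--Spatzier and Margulis, that such factors are the only source of non-homogeneous ergodic measures.
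In types $G_2$, $F_4$ and $E_8$ the conjecture fails for every lattice.
The construction combines Galois descent, closed geodesics on hyperbolic surfaces, and a Baire category argument.
\end{abstract}
\maketitle

\section{Introduction}
Let $\bG$ be a split, almost simple algebraic group over $\QQ$ of rank at least two, with root system $\Phi$. Let $G$ be the identity component of $\bG(\RR)$, let $T\subset G$ be the identity component of a maximal $\QQ$-split torus, let $\Gamma\subset G$ be a lattice, and put $X:=G/\Gamma$.

By Ratner's theorem \cite{Ratner}, the ergodic measures of a unipotent flow on $X$ are algebraic. Nothing of the kind holds for a one-parameter subgroup of $T$. It has long been expected that algebraic behavior returns once the acting diagonal group is large. This expectation has been tested on three kinds of objects.
\begin{itemize}
\item For \emph{divergent trajectories} it is correct. Tomanov and Weiss \cite{TW} described those of $T$. Solan and Tamam \cite{ST} proved that every divergent trajectory of a diagonal group of dimension equal to the $\QQ$-rank has an algebraic explanation.
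\item For \emph{orbit closures} it is false. Counterexamples were found in \cite{Maucourant, Shapira, LS, Tomanov}, and Wang and Wei \cite{WW} recently found bounded ones for the full torus of $\operatorname{Sp}_{2m}(\RR)$.
\item For \emph{invariant probability measures} it has been confirmed under entropy assumptions \cite{KS, EK, EKL, EL}. The zero entropy case is a central problem of the subject, see \cite{Lindenstrauss}.
\end{itemize}

This paper concerns the third item. We show that for many groups $G$ the expectation fails in zero entropy, and that it cannot be rescued by assuming that all elements of $T$ are ergodic, or even weakly mixing. When $\Gamma=\bG(\ZZ)\cap G$, the construction starts from the simplest divergent trajectory, that of the identity coset.

\subsection{Invariant measures}
\begin{de}[Homogeneous measures and rank one factors]
A probability measure $\mu$ on $X$ is \emph{homogeneous} if it is the $F$-invariant measure on a closed orbit of a closed subgroup $F\subset G$.
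A $T$-invariant ergodic measure has a \emph{rank one factor} if some codimension one subgroup of $T$ acts trivially on a nontrivial measurable factor of $(X,\mu)$.
\end{de}

Rees found non-homogeneous ergodic measures on a compact quotient of $\SL_3(\RR)$, see \cite[\S5]{LW}. They live on a closed orbit which fibers over a geodesic flow, and so they have a rank one factor. The measure rigidity conjectures of Katok and Spatzier \cite{KS} and of Margulis \cite{Margulis} express the belief that this is the only obstruction. The factor is usually required to be algebraic, see \cite{Lindenstrauss}. We state a weak form, in which any measurable factor is allowed.

\begin{conj}\label{conj: rigidity}
A $T$-invariant ergodic probability measure on $X$ is homogeneous or has a rank one factor.
\end{conj}

Fix a Chevalley basis of the Lie algebra, with root vectors $X_\alpha$, $\alpha\in\Phi$. The Chevalley involution $\omega$ is the automorphism of $\bG$ with $\omega(X_\alpha)=-X_{-\alpha}$.

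\begin{de}[Standard lattices]\label{def: standard}
Let $k\subset\RR$ be a totally real number field, and let $d\in k$ be a positive non-square all of whose other conjugates are negative. Let $L:=k(\sqrt d)$, with conjugation $\gamma\mapsto\bar\gamma$ over $k$, and set
\[\Gamma_{L/k}:=\{\gamma\in\bG(\mathcal O_L):\bar\gamma=\omega(\gamma)\}.\]
A subgroup of $G$ is a \emph{standard lattice} if it is commensurable with $\bG(\ZZ)$ or with some $\Gamma_{L/k}$.
\end{de}
The $k$-group which defines $\Gamma_{L/k}$ is compact at the other archimedean places of $k$. Hence standard lattices are indeed lattices, and they are uniform when $k\neq\QQ$.

\begin{thm}\label{thm: main}
Assume that $\Phi$ is of type $G_2$, $E_7$, $E_8$, $B_{2n+1}$ with $n\ge1$, or $D_{2n}$ with $n\ge2$, and that $\Gamma$ is a standard lattice. Then there are continuum many $T$-invariant probability measures $\mu$ on $X$ with the following properties.
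\begin{enumerate}[label=\emph{(\arabic*)}, ref=\arabic*]
\item\label{main: support} $\supp\mu=X$, and $\mu$ is singular with respect to the Haar measure.
\item\label{main: mixing} Every $t\in T\setminus\{e\}$ is a weakly mixing transformation of $(X,\mu)$.
\item\label{main: entropy} Every $t\in T$ has zero entropy with respect to $\mu$.
\item\label{main: limit} $\mu$ is a weak limit of invariant probability measures on compact $T$-orbits.
\end{enumerate}
\end{thm}

By (\ref{main: support}) these measures are not homogeneous, and by (\ref{main: mixing}) they are ergodic and have no rank one factor. Thus Conjecture \ref{conj: rigidity} is false. The smallest cases are $G_2$, $\SO(4,3)$ and $\SO(4,4)$.

\begin{remark}[Other formulations]
By ergodicity and full support, $\mu$ gives no mass to any closed orbit of a proper subgroup containing $T$. So it also contradicts the algebraic forms of Conjecture \ref{conj: rigidity}. One can instead assume that no \emph{point} of $\supp\mu$ lies on an orbit with an algebraic rank one factor. Our measures do not satisfy that assumption, and we say nothing about that formulation.
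\end{remark}

Nor can positive entropy be relaxed to the assumption that a given sublinear rate of entropy growth is exceeded infinitely often.

\begin{prop}\label{prop: slow entropy}
Let $t_0\in T$ be a regular element, and let $b_n>0$ satisfy $b_n/n\to0$. The measures in Theorem \emph{\ref{thm: main}} can be chosen so that, for some partition $\xi$ of $X$ into two sets,
\[\limsup_{n\to\infty}\frac1{b_n}H_\mu\Big(\bigvee_{i=0}^{n-1}t_0^{-i}\xi\Big)=\infty.\]
\end{prop}

The closest earlier results are the following. Rees' example supplies our basic move, which is to change a closed geodesic inside a closed orbit of a smaller group. The orbit closures of Wang and Wei \cite{WW} are built from a diagonally embedded $\SL_2$, as are our orbits, but their results do not concern invariant measures. Limits of measures on compact orbits were known to lose mass or to be non-ergodic in some cases \cite{ELMV, SY}. The new ingredient here is a way of repeating Rees' move indefinitely, in directions which generate $G$.

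\subsection{Other groups and lattices}
If full support is not required, two more families are covered. Together with Theorem \ref{thm: main}, this accounts for every irreducible root system of rank at least two whose Weyl group contains $-1$, except for $C_n$, $n\ge2$.

\begin{cor}\label{cor: F4}
Assume that $\Phi$ is of type $F_4$ or $B_{2n}$ with $n\ge2$, and that $\Gamma$ is standard. Then $X$ carries a non-homogeneous $T$-invariant probability measure with properties \emph{(\ref{main: mixing})--(\ref{main: limit})}.
\end{cor}

For three of the exceptional groups the choice of the lattice plays no role.

\begin{cor}\label{cor: all lattices}
In types $G_2$ and $E_8$, Theorem \emph{\ref{thm: main}} holds for every lattice $\Gamma\subset G$. In type $F_4$, so does Corollary \emph{\ref{cor: F4}}.
\end{cor}

The phenomenon is also visible in the space of unimodular lattices.

\begin{cor}\label{cor: SLn}
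Let $n\ge7$, and let $A\subset\SL_n(\RR)$ be the group of matrices
\[\diag(e^{s_1},e^{s_2},e^{s_3},e^{-s_1},e^{-s_2},e^{-s_3},1,\dots,1),\qquad s_1+s_2+s_3=0.\]
There is a non-homogeneous $A$-invariant probability measure on the space $\SL_n(\RR)/\SL_n(\ZZ)$ for which every nontrivial element of $A$ is weakly mixing.
\end{cor}

\subsection{Further research}
We do not treat the full diagonal group of $\SL_n(\RR)$, and our results have no bearing on Littlewood's conjecture. The construction needs a compact orbit for which some root is preserved up to sign by the Galois group. On $\SL_n(\RR)/\SL_n(\ZZ)$, $n\ge3$, there is no such orbit, because the Galois group permutes the coordinates transitively. Such orbits do exist for the lattices $\Gamma_{L/k}$ in $\SL_n(\RR)$, but we do not know how to iterate the construction there.

\begin{question}
Is Conjecture \emph{\ref{conj: rigidity}} true for all lattices in $\SL_n(\RR)$, $n\ge3$?
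\end{question}

For our measures every element of $T$ is rigid (see Lemma \ref{lem: rigid}), so no element is mixing.

\begin{question}
In the setting of Theorem \emph{\ref{thm: main}}, is every $T$-invariant probability measure for which the $T$-action is mixing homogeneous?
\end{question}

\subsection{Overview of the paper}
The measures are generic points in the closure of a family of compact orbits. Each orbit in this family can be written, in several different ways, as a product of copies of one closed geodesic. The argument has four parts.
\begin{itemize}
\item {\bf Root systems:} In \S\ref{sec: Klein} we find several products of commuting copies of $\SL_2$, each containing $T$, which together generate $G$. Their diagonal subgroups share a Klein four-group.
\item {\bf Galois descent:} In \S\ref{sec: quadratic} we single out the points whose rational structure is a twist by this four-group. The key fact is Proposition \ref{prop: synchronized}: this class is preserved when the geodesic is replaced by any other closed geodesic, provided that the same replacement is made in all the factors.
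\item {\bf Hyperbolic dynamics:} In \S\ref{sec: geodesics} we choose the new geodesic so that the measure changes very little.
\item {\bf Spectral theory:} In \S\ref{sec: spectral} we show that alternating between the different products moves the spectrum off every hyperplane.
\end{itemize}
Theorem \ref{thm: main} and Proposition \ref{prop: slow entropy} are deduced in \S\ref{sec: proof}, and the corollaries in \S\ref{sec: corollaries}. The use of Baire category in a space of invariant measures follows Sigmund \cite{Sigmund}, and successive periodic approximation is in the spirit of Anosov and Katok \cite{AK}. In \S\ref{sec: example} we describe the mechanism for $\SO(4,4)$ in terms of matrices. That section can be read first.

\section{A common Klein four-group}\label{sec: Klein}
Until \S\ref{sec: corollaries}, $\Phi$ and $\Gamma$ are as in Theorem \ref{thm: main}. We write $\ft$ for the Lie algebra of $T$, $W$ for the Weyl group, and $\overline{\bG}$ for the adjoint group, which acts on $\bG$ by automorphisms. In all our cases $-1\in W$. If $\Phi$ is simply laced, all roots are called long.

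\begin{de}[Frames]
A \emph{frame} is a basis $B\subset\Phi$ of $\ft^*$ such that distinct $\beta,\beta'\in B$ are orthogonal and $\beta\pm\beta'\notin\Phi$.
\end{de}

Frames exist, by Kostant's cascade construction. Indeed, let $\beta$ be a root of maximal length. If $\alpha\perp\beta$, then $\alpha\pm\beta$ is too long to be a root. The element $-s_\beta\in W$ fixes $\beta$, so it is a product of reflections in roots orthogonal to $\beta$. Hence $\Phi\cap\beta^\perp$ spans $\beta^\perp$ and its Weyl group contains $-1$, and we can continue by induction.

Let $B$ be a frame and choose signs $\varepsilon_\beta=\pm1$ for $\beta\in B$. Let $\varphi_\beta:\SL_2\to\bG$ be the $\QQ$-homomorphism whose differential takes the standard upper and lower nilpotent matrices to $\varepsilon_\beta X_\beta$ and $\varepsilon_\beta X_{-\beta}$. The images commute, so we get a $\QQ$-homomorphism with finite kernel
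\[\varphi_B:=\prod_{\beta\in B}\varphi_\beta:\SL_2^B\to\bG.\]
Put $H_B:=\varphi_B(\SL_2(\RR)^B)\subset G$ and $a_s:=\diag(e^s,e^{-s})$. The map $(s_\beta)\mapsto\varphi_B((a_{s_\beta}))$ is an isomorphism $\RR^B\to T$. In particular, $T\subset H_B$.

Let $V\subset\PGL_2(\QQ)$ be the Klein four-group generated by the classes of
\[m:=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J:=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\]
It is its own centralizer in $\PGL_2(\CC)$. To see this, note that a class commuting with $m$ is diagonal or antidiagonal, and that $\diag(a,1)$ commutes with the class of $J$ only if $a^2=1$.

\begin{thm}\label{thm: Klein}
There are a family $\fB$ of frames, and a choice of signs for each $B\in\fB$, such that the following hold.
\begin{enumerate}[label=\emph{(\arabic*)}, ref=\arabic*]
\item\label{Klein: common} For $B\in\fB$, the map $h\mapsto\Ad\varphi_B(h,\dots,h)$ descends to a $\QQ$-homomorphism $\iota_B:\PGL_2\to\overline\bG$. The restriction $\iota:=\iota_B|_V$ does not depend on $B$, and $\iota(J)=\omega$.
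\item\label{Klein: generate} The groups $H_B$, $B\in\fB$, generate $G$.
\item\label{Klein: subspace} For every subspace $0\ne E\subsetneq\ft^*$ there is $B\in\fB$ with $\spa(E\cap B)\neq E$.
\end{enumerate}
\end{thm}

We first treat a single frame.

\begin{lem}\label{lem: signs}
For every frame $B$, the signs can be chosen in such a way that $\Ad\varphi_B(J,\dots,J)=\omega$.
\end{lem}
\begin{proof}
Start with any signs and put $n:=\Ad\varphi_B(J,\dots,J)$. Then $n$ acts on $\ft$ as $\prod_{\beta\in B}s_\beta=-1$, and $n(X_\beta)=-X_{-\beta}$ for $\beta\in B$. So $\omega^{-1}n$ fixes $\ft$ pointwise. It therefore multiplies each $X_\alpha$ by $\psi(\alpha)$, where $\psi$ is a character of the root lattice $\ZZ\Phi$, and $\psi$ is trivial on $\ZZ B$.

Since $2\alpha=\sum_{\beta\in B}\langle\alpha,\beta^\vee\rangle\beta$, the map
$\alpha\mapsto(\langle\alpha,\beta^\vee\rangle\bmod2)_{\beta\in B}$
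embeds $\ZZ\Phi/\ZZ B$ in $(\ZZ/2)^B$. Extending $\psi$ to the latter group, we find $B'\subset B$ with
\[\psi(\alpha)=\prod_{\beta\in B'}(-1)^{\langle\alpha,\beta^\vee\rangle},\qquad\text{that is,}\qquad\omega^{-1}n=\prod_{\beta\in B'}\Ad\varphi_\beta(-I).\]
Reversing $\varepsilon_\beta$ replaces $\varphi_\beta(J)$ by $\varphi_\beta(J)\varphi_\beta(-I)$. It remains to reverse the signs of the roots in $B'$.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{thm: Klein}}]
For each frame choose signs as in Lemma \ref{lem: signs}. As $J^2=-I$ and $\omega^2=1$, the element $\Ad\varphi_B(-I,\dots,-I)$ is trivial. Hence $\iota_B$ is well defined and $\iota_B(J)=\omega$. It also follows that $\sum_{\beta\in B}\langle\alpha,\beta^\vee\rangle$ is even for every root $\alpha$. The class of $m$ is represented by $\diag(\sqrt{-1},-\sqrt{-1})\in\SL_2(\CC)$, so
\[\iota_B(m)X_\alpha=(-1)^{\chi_B(\alpha)}X_\alpha,\qquad\chi_B(\alpha):=\frac12\sum_{\beta\in B}\langle\alpha,\beta^\vee\rangle\bmod2.\]

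Fix a frame $B_0$ and put $\chi:=\chi_{B_0}$. This is a homomorphism $\ZZ\Phi\to\ZZ/2$, equal to $1$ on $B_0$. Call a root $\gamma$ \emph{even} if $\chi(\gamma)=0$, and let $W_0$ be generated by the reflections in even roots. Since $s_\gamma\alpha-\alpha\in\ZZ\gamma$, the group $W_0$ preserves $\chi$. Define
\[\fB:=\{wB_0:w\in W_0\}.\]
For $w\in W_0$ we have $\chi_{wB_0}=\chi\circ w^{-1}=\chi$. So $\iota_B(m)$ is the same for all $B\in\fB$, which proves (\ref{Klein: common}).

Let $W'$ be generated by the reflections $s_\beta$ with $\beta\in B\in\fB$. We claim that $W'=W$.

Note first that in types $G_2$ and $B_{2n+1}$ the frame $B_0$ contains exactly one short root. There is at most one, because two short roots are either non-orthogonal or add up to a root. There is at least one, because $\prod_{\beta\in B_0}s_\beta=-1$ is not in the Weyl group of the long roots, which have type $A_2$ or $D_{2n+1}$.

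Now let $\alpha\notin\pm B_0$ be a long root. It is not proportional to a short root, so there is a long $\beta\in B_0$ with $\langle\alpha,\beta^\vee\rangle=\pm1$. The roots $\pm\alpha,\pm\beta,\pm s_\beta\alpha$ form a system of type $A_2$. Since $\chi(\alpha)+\chi(s_\beta\alpha)=\chi(\beta)=1$, one of $\alpha$ and $s_\beta\alpha$ is even. Call it $\gamma$. Then $s_\gamma\beta\in s_\gamma B_0\in\fB$. The reflections in $\beta$ and in $s_\gamma\beta$ generate the Weyl group of this $A_2$, so $s_\alpha\in W'$. Thus $W'$ contains all the long reflections. In types $G_2$ and $B_{2n+1}$ it also contains a short reflection, and the long reflections act transitively on the short roots up to sign. The claim follows.

The group generated by the $H_B$ contains the elements $\varphi_\beta(J)$, and hence a representative of every element of $W'=W$. It contains the root subgroups of $B_0$, and $WB_0=\Phi$ because $B_0$ has roots of every length. So it contains all the root subgroups, which proves (\ref{Klein: generate}).

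Finally, if $E=\spa(E\cap B)$, then each $\beta\in B$ lies in $E$ or in $E^\perp$, and $s_\beta E=E$. If this holds for every $B\in\fB$, then $E$ is $W$-invariant. As $W$ acts irreducibly on $\ft^*$, we get (\ref{Klein: subspace}).
\end{proof}

\section{Quadratic points}\label{sec: quadratic}
In this section we define the family of compact orbits. For twisted forms and arithmetic groups we refer to \cite{PR}.

Let $k$ be the field in Definition \ref{def: standard}, with $k=\QQ$ if $\Gamma$ is commensurable with $\bG(\ZZ)$. Regard $\Qb$ as a subfield of $\CC$, and let $\tau\in\Gal(\Qb/k)$ be complex conjugation. The group $V$ acts on $\bG$ by $\QQ$-automorphisms through $\iota$. A continuous homomorphism $z:\Gal(\Qb/k)\to V$ therefore defines a twisted $k$-form $\bG_z$ of $\bG$, with
\[\bG_z(k)=\{g\in\bG(\Qb):\iota(z_\sigma)(\sigma g)=g\text{ for all }\sigma\in\Gal(\Qb/k)\}.\]
If $z_\tau=1$, then $\bG_z(k)\subset\bG(\RR)$.

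\begin{de}[Special and quadratic points]\label{def: special}
A point $x\in X$ is \emph{special} if there is a continuous homomorphism $z:\Gal(\Qb/k)\to V$ such that
\begin{itemize}
\item $z_\tau=1$, and $\bG_z$ is compact at all the archimedean places of $k$ other than $k\subset\RR$;
\item the stabilizer $G_x$ is commensurable with an arithmetic subgroup of $\bG_z(k)$.
\end{itemize}
The point is \emph{quadratic} if $z$ can be chosen with image not contained in $\{1,m\}$.
\end{de}

The identity coset is special. For $\bG(\ZZ)$ take $z=1$. For $\Gamma_{L/k}$ take $z_\sigma=J$ when $\sigma$ is nontrivial on $L$ and $z_\sigma=1$ otherwise, and recall that $\iota(J)=\omega$.

Definition \ref{def: special} does not involve a frame. This is what allows us to apply the next proposition repeatedly, with a different frame each time.

\begin{prop}\label{prop: synchronized}
Let $x$ be special and let $B\in\fB$. There is a torsion-free lattice $\Delta\subset\SL_2(\RR)$ with $\varphi_B(\Delta^B)\subset G_x$, such that the space $Y:=\SL_2(\RR)/\Delta$ and the map
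\[\Pi:Y^B\to X,\qquad\Pi\big((h_\beta\Delta)_\beta\big):=\varphi_B\big((h_\beta)_\beta\big)x,\]
have the following properties.
\begin{enumerate}[label=\emph{(\arabic*)}, ref=\arabic*]
\item\label{sync: old} If $x$ is quadratic, then the identity coset of $Y$ is periodic for the flow $a_s$.
\item\label{sync: new} Every periodic orbit of $a_s$ in $Y$ contains a point $y$ such that $\Pi(y,\dots,y)$ is quadratic.
\end{enumerate}
\end{prop}

\begin{proof}
Let $z$ be as in Definition \ref{def: special}, with image not in $\{1,m\}$ if $x$ is quadratic. By Galois descent,
\[D:=\{a\in M_2(\Qb):z_\sigma\,\sigma(a)\,z_\sigma^{-1}=a\text{ for all }\sigma\}\]
is a quaternion algebra over $k$ which spans $M_2(\Qb)$. As $z_\tau=1$, we have $D\subset M_2(\RR)$. Let $\bS$ be the norm one group of $D$, which is the twist of $\SL_2$ by $z$.

By Theorem \ref{thm: Klein}(\ref{Klein: common}), the map $\varphi_B$ intertwines simultaneous conjugation by $v\in V$ on $\SL_2^B$ with the automorphism $\iota(v)$ of $\bG$. So $\varphi_B$ is a $k$-homomorphism $\bS^B\to\bG_z$. Its kernel is finite, hence $\bS$ is compact at the other archimedean places, and the arithmetic subgroups of $\bS(k)$ are lattices in $\SL_2(\RR)$. The preimage of an arithmetic group under a $k$-homomorphism contains an arithmetic group. We may therefore choose a torsion-free arithmetic $\Delta\subset\bS(k)$ with $\varphi_B(\Delta^B)\subset G_x$. The map $\Pi$ is then well defined and continuous.

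The diagonal torus of $\SL_2$ is normalized by $V$, so it defines a $k$-torus of $\bS$. An element $\sigma$ acts on its characters by $-1$ exactly when $z_\sigma\notin\{1,m\}$. If $x$ is quadratic, this torus is anisotropic over $k$, and so its arithmetic subgroups are cocompact in its archimedean points. Thus $a_s\in\Delta$ for some $s>0$, which proves (\ref{sync: old}).

For (\ref{sync: new}), let $h\Delta$ be periodic, say $h\delta h^{-1}=a_s$ with $\delta\in\Delta$ and $s>0$. The element $i:=\delta-\delta^{-1}\in D$ has trace zero, and $i^2$ is a positive scalar in $k$. Choose an invertible $j\in D$ with $ij=-ji$. Then $j^2\in k$ and $(ij)^2=-i^2j^2$. Replacing $j$ by $ij$ if necessary, we may assume that $j^2>0$.

The matrix $hih^{-1}$ is a multiple of $m$. Hence $hjh^{-1}$ is antidiagonal, and its two entries have the same sign. Replacing $h$ by $a_uh$ for a suitable $u$, which moves the point along its orbit, we make these entries equal. Now
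\begin{equation}\label{eq: normal form}
hih^{-1}=\sqrt{i^2}\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad hjh^{-1}=\pm\sqrt{j^2}\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
We show that $y:=h\Delta$ is as required.

The elements $i,j$ generate the $\Qb$-algebra $M_2(\Qb)$, so by \eqref{eq: normal form} conjugation by $h$ preserves this algebra. Thus $h$ is a scalar multiple of an algebraic matrix. Since $\det h=1$, we get $h\in\SL_2(\Qb\cap\RR)$. Consider the cocycle
\[z'_\sigma:=h\,z_\sigma\,\sigma(h)^{-1}\in\PGL_2(\Qb).\]
For $a\in D$ we have $z'_\sigma\,\sigma(hah^{-1})\,(z'_\sigma)^{-1}=hah^{-1}$. Apply this to $a=i$ and $a=j$. The classes in $\PGL_2$ of the two matrices in \eqref{eq: normal form} are Galois invariant and generate $V$. Hence $z'_\sigma$ centralizes $V$, and so $z'_\sigma\in V$. As the Galois group acts trivially on $V$, the cocycle $z'$ is a continuous homomorphism. Also $z'_\tau=1$, because $h$ is real.

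Let $g:=\varphi_B(h,\dots,h)$, so that $gx=\Pi(y,\dots,y)$ and $\Ad g=\iota_B(h)$. Applying $\iota_B$ to the definition of $z'$ gives
\[\iota(z'_\sigma)=\Ad(g)\,\iota(z_\sigma)\,\sigma(\Ad g)^{-1}.\]
This says that conjugation by $g$ is a $k$-isomorphism $\bG_z\to\bG_{z'}$. Since $G_{gx}=gG_xg^{-1}$, the point $gx$ is special, with homomorphism $z'$.

Suppose that $z'$ takes values in $\{1,m\}$. Then it commutes with $a_s=h\delta h^{-1}$, so $a_s$ is Galois invariant and $e^s\in k$. The element $\delta-e^s$ is then a zero divisor in $D$. So $D$ is split, which forces $k=\QQ$ by compactness at the other places. But $e^s$ is an eigenvalue of an element of an arithmetic group, so it is a unit, and hence $e^s=1$. This contradiction shows that $gx$ is quadratic.
\end{proof}

For a periodic orbit $c\subset Y$, let $\nu_c$ be its invariant probability measure. The map $\Pi$ intertwines the coordinatewise action of $\RR^B$ on $Y^B$ with the action of $T$. So for $y\in c$ the set $\Pi(c^B)$ is the $T$-orbit of $\Pi(y,\dots,y)$, and it is compact. By Proposition \ref{prop: synchronized}(\ref{sync: old}), every quadratic point $x$ has a compact $T$-orbit. We write $\mu_x$ for the invariant probability measure on a compact orbit $Tx$. Then
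\begin{equation}\label{eq: product}
\Pi_*\big(\nu_c^{\otimes B}\big)=\mu_{\Pi(y,\dots,y)}\qquad\text{for }y\in c.
\end{equation}

\begin{de}[The space of measures]
Let $\cP:=\{\mu_x:x\text{ is quadratic}\}$. Let $\cK$ be the closure of $\cP$ in the space of Borel probability measures on $X$, with the weak topology.
\end{de}

Applying Proposition \ref{prop: synchronized}(\ref{sync: new}) to the identity coset shows that $\cP\ne\emptyset$. The space $\cK$ consists of $T$-invariant measures. It is closed in a Polish space, so Baire's theorem applies to it, whether or not $X$ is compact. A property is \emph{generic} if it holds on a dense $G_\delta$ subset of $\cK$.

\section{Changing the geodesic}\label{sec: geodesics}
We need two standard facts about geodesic flows. Call an invariant probability measure $\nu$ on $Y$ a \emph{$K$-measure} if every $a_s$, $s\ne0$, has completely positive entropy, meaning that every nontrivial finite partition has positive entropy. This property passes to products and to factors, and it implies weak mixing.

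\begin{prop}\label{prop: rank one}
Let $\Delta\subset\SL_2(\RR)$ be a torsion-free lattice, and let $c$ be a periodic orbit in $Y=\SL_2(\RR)/\Delta$.
\begin{enumerate}[label=\emph{(\arabic*)}, ref=\arabic*]
\item\label{one: dense} There are periodic orbits $c_n$ with $\nu_{c_n}\to\nu_c$, such that every point of $Y$ is a limit of points $y_n\in c_n$.
\item\label{one: K} The measure $\nu_c$ is a limit of $K$-measures, each of which is a limit of measures of periodic orbits.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $y_0\in c$ and an exhaustion of $Y$ by compact sets $C_n$. The flow is ergodic for the Haar measure. So there is an orbit segment which begins and ends within $1/n$ of $y_0$, and passes within $1/n$ of every point of $C_n$. Follow it by so many turns around $c$ that the segment takes at most $1/n$ of the total time. For large $n$, the Anosov closing lemma gives a periodic orbit $c_n$ which shadows this closed pseudo-orbit with error $O(1/n)$. This proves (\ref{one: dense}).

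For (\ref{one: K}), let $\delta\in\Delta$ correspond to $c$. Choose a convex cocompact Schottky group $\Delta_0\subset\Delta$ of rank two which contains a nontrivial power of $\delta$. Then $c$ is covered by a periodic orbit $c_0$ in $Y_0:=\SL_2(\RR)/\Delta_0$. The space $Y_0$ is a double cover of the unit tangent bundle of a convex cocompact surface. Hence $c_0$ lies in a compact basic hyperbolic set $\Lambda$, which projects onto the non-wandering set of the geodesic flow of this surface. The lengths of the closed geodesics do not lie in a discrete subgroup of $\RR$ \cite{Dalbo}. So $\Lambda$ is not a constant time suspension, and it is topologically mixing \cite{Bowen}.

On a topologically mixing basic set, every H\"older potential has a unique equilibrium state, and this state is Bernoulli \cite{BR, RatnerB}. Moreover, the measures of periodic orbits are dense among the invariant probability measures \cite{Sigmund}. Let $\nu_\lambda$ be the equilibrium state of $-\lambda\operatorname{dist}(\cdot,c_0)$. Comparing it with $\nu_{c_0}$ gives
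\[\lambda\int\operatorname{dist}(\cdot,c_0)\,d\nu_\lambda\le h_{\rm top}(\Lambda).\]
Therefore $\nu_\lambda\to\nu_{c_0}$ as $\lambda\to\infty$. The images of the $\nu_\lambda$ in $Y$ are the required measures.
\end{proof}

\begin{de}[Product measures]
Let $B\in\fB$. A \emph{$B$-product measure} is an element of $\cK$ of the form $\Pi_*(\nu^{\otimes B})$, where $\Pi$ is as in Proposition \ref{prop: synchronized} and $\nu$ is a $K$-measure.
\end{de}

\begin{cor}\label{cor: products dense}
For each $B\in\fB$, the $B$-product measures are dense in $\cK$.
\end{cor}
\begin{proof}
Let $x$ be quadratic, and apply Proposition \ref{prop: synchronized} to $x$ and $B$. The map $\nu\mapsto\Pi_*(\nu^{\otimes B})$ is continuous. By \eqref{eq: product} and Proposition \ref{prop: synchronized}, it sends the measure of every periodic orbit into $\cP$, and it sends one of them to $\mu_x$. Proposition \ref{prop: rank one}(\ref{one: K}) now shows that $\mu_x$ is a limit of $B$-product measures.
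\end{proof}

\begin{cor}\label{cor: full support}
A generic $\mu\in\cK$ has full support.
\end{cor}
\begin{proof}
Let $U\subset X$ be open and nonempty. The set $\{\mu\in\cK:\mu(U)>0\}$ is open. Since $X$ has a countable base, it suffices to show that this set meets every nonempty open $\cN\subset\cK$.

Let $Z$ be the closure of the union of the orbits $Tx$, over all quadratic $x$ with $\mu_x\in\cN$. Then $Z\neq\emptyset$. Take such an $x$ and any $B\in\fB$, and write $\mu_x=\Pi_*(\nu_c^{\otimes B})$ as above. Let $c_n$ be as in Proposition \ref{prop: rank one}(\ref{one: dense}). Each $\Pi(c_n^B)$ is the orbit of a quadratic point, and its measure tends to $\mu_x$. Hence $\Pi(c_n^B)\subset Z$ for large $n$. Letting $n\to\infty$, we get
\[H_BTx=H_Bx=\Pi(Y^B)\subset Z.\]
So $Z$ is invariant under every $H_B$. By Theorem \ref{thm: Klein}(\ref{Klein: generate}) it is $G$-invariant, and $Z=X$. In particular, $\mu_x(U)>0$ for some $\mu_x\in\cN$.
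\end{proof}

\section{Spectral measures}\label{sec: spectral}
A $B$-product measure is a factor of a product of rank one systems, so we cannot expect the kernels of the roots in $B$ to act ergodically on it. In this section we remove this defect by using all the frames in $\fB$.

\begin{thm}\label{thm: weak mixing}
For a generic $\mu\in\cK$, every $t\in T\setminus\{e\}$ is weakly mixing.
\end{thm}

We prove the theorem after three lemmas. Fix $f\in C_c(X)$. For $\mu\in\cK$, let $\sigma_\mu$ be the spectral measure of $f-\mu(f)$. It is the finite positive measure on $\ft^*$ with
\[\int_{\ft^*}e^{\sqrt{-1}\,\lambda(H)}\,d\sigma_\mu(\lambda)=\int_Xf(\exp(H)x)\overline{f(x)}\,d\mu(x)-|\mu(f)|^2,\qquad H\in\ft.\]
Let $M(\mu)$ be the supremum of $\sigma_\mu(P)$ over all affine hyperplanes $P\subset\ft^*$.

\begin{lem}\label{lem: usc}
The function $M$, and the function $\mu\mapsto\sigma_\mu(E)$ for any subspace $E$, are upper semicontinuous on $\cK$.
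\end{lem}
\begin{proof}
If $\mu_n\to\mu$, then $\sigma_{\mu_n}\to\sigma_\mu$ weakly, by L\'evy's continuity theorem. This gives the second assertion. For the first, suppose that $\sigma_{\mu_n}(P_n)\ge\varepsilon>0$ for affine hyperplanes $P_n$. By tightness, the $P_n$ meet a fixed compact set. So along a subsequence they converge to an affine hyperplane $P$. Using tightness again, for every $r>0$ the closed $r$-neighborhood of $P$ has $\sigma_\mu$-measure at least $\varepsilon$. Hence $\sigma_\mu(P)\ge\varepsilon$.
\end{proof}

\begin{lem}\label{lem: spreading}
Let $\mu$ be a $B$-product measure and let $P\subset\ft^*$ be an affine subspace. If $0\notin P$, then $\sigma_\mu(P)=0$. If $0\in P$, then
\[\sigma_\mu(P)=\sigma_\mu(\spa(P\cap B)).\]
\end{lem}
\begin{proof}
Write $\mu=\Pi_*(\nu^{\otimes B})$, and let $L^2_0(\nu)$ be the space of functions of mean zero. There is a $T$-invariant orthogonal decomposition
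\[L^2(\nu^{\otimes B})=\bigoplus_{B'\subset B}\ \bigotimes_{\beta\in B'}L^2_0(\nu).\]
Decomposing $f\circ\Pi-\mu(f)$ accordingly, we get $\sigma_\mu=\sum_{B'\ne\emptyset}\sigma_{B'}$.

Since $\nu$ is weakly mixing, the maximal spectral type of the flow on $L_0^2(\nu)$ has no atoms. Use the coordinates on $\ft^*$ given by the basis $B$. Then $\sigma_{B'}$ is carried by $\spa B'$, and on this space it is absolutely continuous with respect to a product of non-atomic measures. By Fubini's theorem, it vanishes on every proper affine subspace of $\spa B'$.

So $P$ carries all of $\sigma_{B'}$ if $\spa B'\subset P$, and none of it otherwise. The inclusion holds exactly when $0\in P$ and $B'\subset P\cap B$. Both assertions follow.
\end{proof}

\begin{lem}\label{lem: subspaces}
Let $E\subsetneq\ft^*$ be a linear subspace. Then $\sigma_\mu(E)=0$ for a generic $\mu\in\cK$.
\end{lem}
\begin{proof}
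By Lemma \ref{lem: usc}, the set $\{\mu:\sigma_\mu(E)<\varepsilon\}$ is open for each $\varepsilon>0$. We show that it is dense, by induction on $\dim E$. If $E=0$, it contains $\cP$, because the measures in $\cP$ are ergodic.

Suppose that $E\ne0$. By Theorem \ref{thm: Klein}(\ref{Klein: subspace}) there is $B\in\fB$ such that $E':=\spa(E\cap B)$ is strictly smaller than $E$. Let $\cN\subset\cK$ be open and nonempty. By induction, the open set $\{\mu\in\cN:\sigma_\mu(E')<\varepsilon\}$ is nonempty. By Corollary \ref{cor: products dense} it contains a $B$-product measure $\mu$. Lemma \ref{lem: spreading} gives $\sigma_\mu(E)=\sigma_\mu(E')<\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{thm: weak mixing}}]
Fix $B\in\fB$, $\varepsilon>0$ and a nonempty open set $\cN\subset\cK$. By Lemmas \ref{lem: usc} and \ref{lem: subspaces}, the set
\[\{\mu\in\cN:\sigma_\mu(\spa B')<\varepsilon\text{ for all }B'\subsetneq B\}\]
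is open and nonempty. So it contains a $B$-product measure $\mu$, and $M(\mu)<\varepsilon$ by Lemma \ref{lem: spreading}. Thus the open set $\{M<\varepsilon\}$ is dense, and $M=0$ generically.

Let $f$ run over a countable, uniformly dense subset of $C_c(X)$. The vectors whose spectral measure vanishes on a given Borel set form a closed subspace of $L^2(\mu)$. Hence, for a generic $\mu$, the spectral measure of every function in $L^2_0(\mu)$ vanishes on every affine hyperplane.

Let $\mu$ be such a measure and let $t=\exp(H)$ with $H\ne0$. The spectral measure of an eigenfunction of $t$ in $L_0^2(\mu)$ is carried by a set of the form $\{\lambda:\lambda(H)\in\theta+2\pi\ZZ\}$. This is a countable union of affine hyperplanes, so the eigenfunction is zero. Therefore $t$ is weakly mixing.
\end{proof}

\section{Proof of Theorem \ref{thm: main}}\label{sec: proof}
The properties obtained so far are shared by the Haar measure. The next one is not.

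\begin{lem}\label{lem: rigid}
A generic $\mu\in\cK$ has the following property. For every $t\in T$ there are integers $n_l\ge1$ such that $f\circ t^{n_l}\to f$ in $L^2(\mu)$ for all $f\in L^2(\mu)$.
\end{lem}
\begin{proof}
Let $F\subset C_c(X)$ be finite, $C\subset T$ compact, and $\varepsilon>0$. Consider the set of $\mu\in\cK$ such that for every $t\in C$ there is $n\ge1$ with
\[\max_{f\in F}\|f\circ t^n-f\|_{L^2(\mu)}<\varepsilon.\]
For fixed $n$ the left-hand side is jointly continuous in $(\mu,t)$. As $C$ is compact, our set is open. It contains $\cP$, because $t$ acts on a compact $T$-orbit as a translation of a torus. Now intersect over $\varepsilon=1/l$, an exhaustion of $T$ by compact sets, and an increasing sequence of sets $F$ with uniformly dense union.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{thm: main}}]
Let $\mu\in\cK$ satisfy the conclusions of Corollary \ref{cor: full support}, Theorem \ref{thm: weak mixing} and Lemma \ref{lem: rigid}. It has full support and satisfies (\ref{main: mixing}). Property (\ref{main: limit}) holds by the definition of $\cK$.

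For $t\in T$ and a finite partition $\xi$, Lemma \ref{lem: rigid} gives
\[h_\mu(t,\xi)=H_\mu\Big(\xi\,\Big|\bigvee_{n\ge1}t^{-n}\xi\Big)\le H_\mu(\xi\mid t^{-n_l}\xi)\xrightarrow{l\to\infty}0.\]
This proves (\ref{main: entropy}). The Haar measure has positive entropy, so it differs from $\mu$. Both measures are $T$-ergodic, hence they are mutually singular, and (\ref{main: support}) follows.

An isolated point of $\cK$ would belong to $\cP$ and would also be generic. This is impossible, as the measures in $\cP$ do not have full support. So $\cK$ is a nonempty perfect Polish space, and each of its dense $G_\delta$ subsets has the cardinality of the continuum.
\end{proof}

\begin{proof}[Proof of Proposition \emph{\ref{prop: slow entropy}}]
Fix $B\in\fB$ and a countable dense set $\mathcal D\subset\cK$ of $B$-product measures. Since $t_0$ is regular, it acts by a nonzero time in every factor of $Y^B$. Hence $t_0$ has completely positive entropy for every $\mu\in\mathcal D$.

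Choose an open ball $U\subset X$, with $\overline U\ne X$, whose boundary is null for all $\mu\in\mathcal D$. Put $\xi:=\{U,X\setminus U\}$ and $\xi_n:=\bigvee_{i=0}^{n-1}t_0^{-i}\xi$. The function $\mu\mapsto H_\mu(\xi_n)$ is continuous at every point of $\mathcal D$.

By Corollary \ref{cor: full support}, the measures which charge both $U$ and $X\setminus\overline U$ form a dense open set. For $\mu\in\mathcal D$ in this set we have $h_\mu(t_0,\xi)>0$, and $H_\mu(\xi_n)\ge n\,h_\mu(t_0,\xi)$ for all $n$. So for every $N$ the set
\[\{\mu\in\cK:H_\mu(\xi_n)>Nb_n\text{ for some }n\ge N\}\]
has dense interior. The required property is therefore generic, and it can be imposed together with the others.
\end{proof}

\section{Passing to other quotients}\label{sec: corollaries}
A homogeneous measure is equivalent to the Riemannian volume of its support. So a measure whose support is a closed orbit, and which is singular with respect to the volume of this orbit, is not homogeneous.

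\begin{proof}[Proof of Corollary \emph{\ref{cor: F4}}]
The long roots form a closed subsystem of type $D_4$ or $D_{2n}$. The corresponding subgroup $\bG'\subset\bG$ is split and almost simple. Its real identity component $G'$ contains $T$, and $\omega$ restricts to its Chevalley involution. Hence $\Gamma\cap G'$ is a standard lattice in $G'$, and $G'/(\Gamma\cap G')$ embeds in $X$ as a closed orbit. Apply Theorem \ref{thm: main} to this orbit.
\end{proof}

\begin{proof}[Proof of Corollary \emph{\ref{cor: all lattices}}]
In these types $\bG$ is simply connected and equal to its automorphism group, and $\bG(\RR)$ is connected. By the arithmeticity theorem \cite[Chapter IX]{MargulisBook}, $\Gamma$ is commensurable with an arithmetic subgroup of a form $\bG'$ of $\bG$ over a totally real field $k\subset\RR$. This form is split at the given real place and compact at the others.

The $k$-forms of $\bG$ are classified by $H^1(k,\bG)$. By the Hasse principle for simply connected groups \cite[Theorem 6.6]{PR}, they are determined by their real completions. So $\bG'$ is split if $k=\QQ$, and otherwise it is $k$-isomorphic to the group defining $\Gamma_{L/k}$, for any $d$ as in Definition \ref{def: standard}. Thus $\Gamma$ is conjugate to a standard lattice. Conjugate lattices have isomorphic quotients as $G$-spaces.
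\end{proof}

\begin{proof}[Proof of Corollary \emph{\ref{cor: SLn}}]
Let $\bG$ be of type $G_2$. Embed it in $\SL_7\subset\SL_n$ by its seven-dimensional representation, written in a rational basis of weight vectors. The weights are zero and the six short roots, so for a suitable order of the basis the image of $T$ is $A$. The lattice $\Gamma:=G\cap\SL_n(\ZZ)$ is standard, and $G/\Gamma$ is a closed orbit in $\SL_n(\RR)/\SL_n(\ZZ)$. Apply Theorem \ref{thm: main} to this orbit.
\end{proof}

\section{The example of $\SO(4,4)$}\label{sec: example}
We end by showing what Theorem \ref{thm: Klein} and Proposition \ref{prop: synchronized} amount to in type $D_4$.

\subsection{The space}
Consider the quadratic form $\det u+\det v$ on $M_2(\QQ)\oplus M_2(\QQ)$. It is split, of dimension eight. The group $\SL_2^4$ acts by isometries,
\[(h_1,h_2,h_3,h_4)(u,v)=(h_1uh_2^{-1},\,h_3vh_4^{-1}).\]
This subgroup corresponds to the frame $\{e_1\pm e_2,\,e_3\pm e_4\}$.

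\subsection{Two products containing the same torus}
A closed geodesic on the modular surface gives a real quadratic field $F\subset M_2(\QQ)$. There is an orthogonal decomposition $M_2(\QQ)=F\oplus Fj$, where conjugation by $j$ induces the nontrivial automorphism of $F$. Use this geodesic in all four factors. The resulting torus preserves four rational planes,
\[(F\oplus Fj)\oplus(F\oplus Fj).\]
Exchanging the two copies of $Fj$ is a rational isometry which normalizes the torus. It conjugates $\SL_2^4$ to a second copy of $\SL_2^4$, defined over $\QQ$ and containing the same torus. This copy corresponds to the frame $\{e_1\pm e_4,\,e_3\pm e_2\}$.

In the second copy the compact orbit is again a product of four equal closed geodesics, now on a finite cover of the modular surface. Replace them by four copies of a much longer geodesic, which follows the old one for most of its length. It has its own quadratic field $F'$, which gives four new rational planes, and the exchange can be made again.

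It is essential that the factors use the same field. If $h_1$ and $h_2$ ranged over the tori of two non-isomorphic quadratic fields, then $M_2(\QQ)$ would be one-dimensional over their compositum. It would contain no invariant rational plane, and there would be nothing to exchange.

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{Bowen} R. Bowen, \emph{Periodic orbits for hyperbolic flows}, Amer. J. Math. \textbf{94} (1972), 1--30.

\bibitem{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. \textbf{29} (1975), 181--202.

\bibitem{Dalbo} F. Dal'bo, \emph{Remarques sur le spectre des longueurs d'une surface et comptages}, Bol. Soc. Brasil. Mat. \textbf{30} (1999), 199--221.

\bibitem{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups $G$}, Comm. Pure Appl. Math. \textbf{56} (2003), 1184--1221.

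\bibitem{EKL} M. Einsiedler, A. Katok, and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. \textbf{164} (2006), 513--560.

\bibitem{EL} M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant under tori on quotients of semisimple groups}, Ann. of Math. \textbf{181} (2015), 993--1031.

\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel, and A. Venkatesh, \emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math. J. \textbf{148} (2009), 119--174.

\bibitem{KS} A. Katok and R. J. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 751--778.

\bibitem{Lindenstrauss} E. Lindenstrauss, \emph{Recent progress on rigidity properties of higher rank diagonalizable actions and applications}, in Dynamics, Geometry, Number Theory, Univ. Chicago Press (2022), 362--425.

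\bibitem{LS} E. Lindenstrauss and U. Shapira, \emph{Homogeneous orbit closures and applications}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 785--807.

\bibitem{LW} E. Lindenstrauss and B. Weiss, \emph{On sets invariant under the action of the diagonal group}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1481--1500.

\bibitem{MargulisBook} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer (1991).

\bibitem{Margulis} G. A. Margulis, \emph{Problems and conjectures in rigidity theory}, in Mathematics: Frontiers and Perspectives, Amer. Math. Soc. (2000), 161--174.

\bibitem{Maucourant} F. Maucourant, \emph{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann. of Math. \textbf{171} (2010), 557--570.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press (1994).

\bibitem{RatnerB} M. Ratner, \emph{Anosov flows with Gibbs measures are also Bernoullian}, Israel J. Math. \textbf{17} (1974), 380--391.

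\bibitem{Ratner} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. \textbf{134} (1991), 545--607.

\bibitem{Shapira} U. Shapira, \emph{A solution to a problem of Cassels and Diophantine properties of cubic numbers}, Ann. of Math. \textbf{173} (2011), 543--557.

\bibitem{Sigmund} K. Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. \textbf{94} (1972), 31--37.

\bibitem{ST} O. N. Solan and N. Tamam, \emph{On topologically big divergent trajectories}, Duke Math. J. \textbf{172} (2023).

\bibitem{SY} O. N. Solan and Y. Yifrach, \emph{Tori approximation of families of diagonally invariant measures}, Geom. Funct. Anal. \textbf{33} (2023).

\bibitem{Tomanov} G. Tomanov, \emph{Locally divergent orbits on Hilbert modular spaces}, Int. Math. Res. Not. (2013), no. 6, 1404--1433.

\bibitem{TW} G. Tomanov and B. Weiss, \emph{Closed orbits for actions of maximal tori on homogeneous spaces}, Duke Math. J. \textbf{119} (2003), 367--392.

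\bibitem{WW} Z. W. Wang and Y. Wei, \emph{Inhomogeneous bounded orbits of diagonal groups}, arXiv:2612.46066.

\end{thebibliography}
\end{document}
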